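\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\df}{df}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
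\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\dist}{dist}

\title[Spherical families and Morse theory]{Spherical families of flat bundles and the Morse theory of odd-dimensional hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Betti numbers of congruence covers of an odd-dimensional hyperbolic manifold grow sublinearly in the volume, so the Morse inequalities cannot force a linear number of critical points. We obtain stronger inequalities by applying the Borsuk--Ulam theorem to spherical families of flat bundles.

For congruence covers of closed arithmetic manifolds of simplest type, in every dimension $2k+1\geq 5$, we show that each CW model has at least $c\cdot\vol$ cells in dimensions $k$ and $k+1$. For principal congruence covers of large level, divisible by a fixed integer, we also show that each Morse function has a level set with $k$th Betti number at least $c\cdot \vol$. We give applications to deficiency and to Lagrangian intersections.
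\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Morse, the usual way to show that every function on a manifold has many critical points has been to show that the manifold has a lot of homology. For closed hyperbolic manifolds of even dimension this gives a bound proportional to the volume, by the Gauss--Bonnet theorem. In odd dimensions all the $\ell^2$--Betti numbers vanish, and along a tower of congruence covers every Betti number is $o(\vol)$.

Lackenby~\cite{La} nevertheless proved that the Heegaard genus of congruence covers of an arithmetic $3$--manifold grows linearly in the volume. His argument uses minimal surfaces, whose area is bounded by their genus. The general problem of bounding critical points, and the homology of level sets, from below by the volume was studied by Gromov~\cite{Gr}. To our knowledge, no linear bound was known for the congruence covers of any hyperbolic manifold of odd dimension $n\geq 5$. We prove such bounds, in each of these dimensions, for closed arithmetic manifolds of simplest type.

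Our starting point is the idea behind Ramras's topological Atiyah--Segal map~\cite{Ra}; see also~\cite{BR}. That map replaces a single representation by a spherical family
\[
\rho\colon S^m\longrightarrow \Hom(G,U(N))
\]
and records the topology of the resulting bundle, which is invisible in each member of the family. We use this idea, with general linear families, to count cells. A complex with $d$ cells of dimension $k$ provides $Nd$ linear functionals that detect degree $k$ cohomology with coefficients in any flat bundle of rank $N$. A large sphere of flat bundles, each carrying a nonzero class, then gives an odd map from that sphere to $\C^{Nd}\setminus\{0\}$. The Borsuk--Ulam theorem bounds $d$ from below, even if each individual cohomology group is small.

The flat bundles are obtained by cutting along a hypersurface with many components and regluing. In Sections~\ref{fam-sec} and~\ref{cut-sec} we reduce the existence of a suitable family to an expansion property of the cohomology of the hypersurface. In Sections~\ref{sphere-sec} and~\ref{tower-sec} we prove this property for totally geodesic hypersurfaces, using Hodge theory on the sphere at infinity. Section~\ref{cong-sec} contains the following consequences, in dimension $n=2k+1\geq5$.

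\begin{itemize}
\item Every CW complex homotopy equivalent to a congruence cover has at least $c\cdot\vol$ cells in each of the dimensions $k$ and $k+1$. The same holds for algebraic chain complexes over the group ring (Theorem~\ref{cells}). Thus the minimal number of critical points of a Morse function grows linearly in the volume.

\item On principal congruence covers of large level, divisible by a fixed integer, every Morse function has a regular level set with $k$th Betti number at least $c\cdot\vol$ (Theorem~\ref{levels}). This extends Lackenby's theorem to higher dimensions. Here the expansion property can be applied directly, without families.

\item In dimension $5$, every presentation of a torsion-free congruence subgroup has at least $c\cdot \vol-1$ more relators than generators. There is also a linear lower bound for Lagrangian intersections in the cotangent bundle (Corollary~\ref{apps}).

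\item Every closed hyperbolic $n$--manifold containing a closed totally geodesic hypersurface, arithmetic or not, has a cofinal tower of covers with the same properties (Theorem~\ref{nonarith}).
\end{itemize}

Earlier work, and the cases our method does not reach, are discussed in Section~\ref{prev-sec}.

\section{Spherical families of representations of free groups}\label{fam-sec}

In this section we bound from below the number of generators of certain modules over a free group. Fix a finite set $I$, let $F$ be the free group on symbols $x_e$, $e\in I$, and put $R=\C[F]$.

\begin{definition}
A \emph{graded relation} is a finite-dimensional complex vector space $U=\bigoplus_{e\in I}U_e$ together with a subspace $\Lambda\subset U\oplus U$ such that $\dim\Lambda=\dim U$. We write $D$ for this dimension. A subspace $S\subset U$ is \emph{graded} if it is the sum of the spaces $S\cap U_e$. Its \emph{defect} is
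\[
\df(S)=\dim S-\dim\bigl(\Lambda\cap(S\oplus S)\bigr).
\]
For $1\leq s\leq D$, let $h(s)$ be the least defect of a graded subspace with $s/2\leq\dim S\leq s$.
\end{definition}

Let $L$ be the left $R$--module generated by the vector space $\Lambda^*$, subject to the relations
\[
x_e\cdot(u\circ \mathrm{pr}_1)=u\circ\mathrm{pr}_2,\qquad u\in U_e^*.
\]
For a representation $\rho\colon F\to GL_N(\C)$, the space $\Hom_R(L,\rho)$ consists of those $(\xi,\eta)\in\Lambda\otimes\C^N$ that satisfy $\rho(x_e)\xi_e=\eta_e$ for all $e$.

\begin{theorem}\label{gen}
If $L$ is generated by $d$ elements, then $h(s)\leq 4d$ for all $s$.
\end{theorem}

Since $h(s)\leq D$, we may assume $d<D$. We first describe the representations that will be used. Regard $U\oplus U$ as graded by $I'=I\times\{1,2\}$, and fix inner products on $U$ and $\Lambda$ for which the $U_e$ are orthogonal. Define $a,b\colon\Lambda\oplus\Lambda\to U\oplus U$ on $v=((\xi_1,\eta_1),(\xi_2,\eta_2))$ by
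\[
a(v)=(\eta_1-\xi_1,\ \eta_2-\xi_2),\qquad b(v)=(\eta_2,\ \xi_1).
\]
A tuple $w=(w_f)_{f\in I'}$ of $N\times N$ matrices determines a representation
\[
\rho_w(x_e)=\begin{pmatrix}1&w_{e,1}\\0&1\end{pmatrix}\begin{pmatrix}1&0\\w_{e,2}&1\end{pmatrix}\in GL_{2N}(\C).
\]
Multiplying out, one sees that an element $\ell$ of $(\Lambda\oplus\Lambda)\otimes\C^N=\Lambda\otimes\C^{2N}$ lies in $\Hom_R(L,\rho_w)$ exactly when $a(\ell)=w\,b(\ell)$. Here $w_f$ acts on the factor $\C^N$ in degree $f$.

Lift $d$ generators of $L$ to $R\otimes\Lambda^*$. Evaluating on these lifts defines a vector $\ev_w(\ell)\in\C^{2Nd}$ for all $w$ and $\ell$. It is linear in $\ell$ and polynomial in $w$, and
\begin{equation}\label{detect}
a(\ell)=w\,b(\ell)\ \text{ and }\ \ev_w(\ell)=0\quad\Longrightarrow\quad\ell=0.
\end{equation}

Let $\cY$ be the compact convex set of positive semidefinite operators of trace one on $U\oplus U$ that preserve the grading. For $K>0$ and $Y\in\cY$, consider the Hermitian operator
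\[
Q_Y=K^2\,b^*Yb-a^*Ya
\]
on $\Lambda\oplus\Lambda$.

\begin{lemma}\label{BU}
For every $K>0$ there is $Y\in\cY$ such that $Q_Y$ has at least $2D-2d$ negative eigenvalues.
\end{lemma}

\begin{proof}
Suppose that every $Q_Y$ has at most $\mu=2D-2d-1$ negative eigenvalues. Choose $N>2D\mu$, and let $\mathbb S$ be the unit sphere of $(\Lambda\oplus\Lambda)\otimes\C^N$. It has dimension $4DN-1$.

Fix $\varepsilon>0$, and write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. For $\ell\in\mathbb S$, let $Y(\ell)$ and $w(\ell)$ be the minimizers of
\[
\langle Q_Y\ell,\ell\rangle+\varepsilon\|Y\|_2^2
\qquad\text{and}\qquad
|a(\ell)-w\,b(\ell)|^2+\varepsilon\|w\|_2^2,
\]
over $\cY$ and over the set $\{w:\|w_f\|\leq K\text{ for all }f\}$ respectively. Both functions are strictly convex, so the minimizers are unique, continuous in $\ell$, and unchanged under $\ell\mapsto-\ell$. In particular we have a spherical family
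\[
\mathbb S\longrightarrow\Hom(F,GL_{2N}(\C)),\qquad\ell\longmapsto\rho_{w(\ell)},
\]
which descends to real projective space.

Let $Q_Y^-$ be the negative part of $Q_Y$. Viewed as a $2D\times N$ matrix, $Q_Y^-\ell$ has rank at most $\mu$. Such matrices form an algebraic cone of dimension at most $\mu(N+2D)$. A generic linear map $\pi$ to $\C^{\mu(N+2D)}$ therefore kills no nonzero element of the cone. The map
\[
\ell\longmapsto\bigl(\pi Q^-_{Y(\ell)}\ell,\ \ev_{w(\ell)}(\ell)\bigr)
\]
is odd, and its target has complex dimension $2DN-N+2D\mu<2DN$. By the Borsuk--Ulam theorem it has a zero $\ell_\varepsilon$. There $\langle Q_{Y(\ell_\varepsilon)}\ell_\varepsilon,\ell_\varepsilon\rangle\geq0$, so minimality gives $\langle Q_Y\ell_\varepsilon,\ell_\varepsilon\rangle\geq-\varepsilon$ for every $Y\in\cY$.

Let $(\ell,w)$ be a limit point of $(\ell_\varepsilon,w(\ell_\varepsilon))$ as $\varepsilon\to0$. Then $|\ell|=1$ and $\ev_w(\ell)=0$. Moreover $\langle Q_Y\ell,\ell\rangle\geq0$ for all $Y\in \cY$, and $w$ minimizes $|a(\ell)-w\,b(\ell)|$ among tuples of norm at most $K$.

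Regard the components $a(\ell)_f$ and $b(\ell)_f$ as linear maps to $\C^N$ from the dual of the summand of degree $f$. Taking $Y$ of rank one gives $|a(\ell)_f(u)|\leq K|b(\ell)_f(u)|$ for all $u$. Hence $a(\ell)_f=w'_f\,b(\ell)_f$ for some $w'_f$ of norm at most $K$. The minimum is therefore zero, and $a(\ell)=w\,b(\ell)$. This contradicts~\eqref{detect}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gen}]
For each $K$, choose $Y$ as in Lemma~\ref{BU}, and a subspace $\Lambda_K$ of dimension $2D-2d$ on which $Q_Y$ is negative definite. After a small perturbation, $Y$ is positive definite. Choose an orthonormal basis of homogeneous eigenvectors of $Y$. Let $T_K$ be spanned by the $s$ of them with the smallest eigenvalues, and let $\lambda$ be the largest of these $s$ eigenvalues.

The space of $v\in\Lambda_K$ with $av\in T_K$ has dimension at least $s-2d$, and its elements satisfy
\[
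K^2\lambda\,\dist(bv,T_K)^2\leq K^2\langle Ybv,bv\rangle\leq\langle Yav,av\rangle\leq\lambda|av|^2 .
\]
Let $K\to\infty$ along a subsequence. We obtain a graded subspace $T=T_1\oplus T_2$ of $U\oplus U$, of dimension $s$, such that $\{v:av\in T,\ bv\in T\}$ has dimension at least $s-2d$. This space is $C_1\oplus C_2$, where
\begin{align*}
C_1&=\{(\xi,\eta)\in\Lambda:\eta-\xi\in T_1,\ \xi\in T_2\},\\
C_2&=\{(\xi,\eta)\in\Lambda:\eta-\xi\in T_2,\ \eta\in T_1\}.
\end{align*}

Put $S=T_1+T_2\subset U$. Then $S$ is graded, $s/2\leq\dim S\leq s$, and both $C_j$ lie in $\Lambda\cap(S\oplus S)$. The map $\delta\colon\Lambda\to U$, $\delta(\xi,\eta)=\eta-\xi$, has kernel $\Hom_R(L,\C)$, which has dimension at most $d$. So the codimensions of $\delta C_1$ in $T_1$ and of $\delta C_2$ in $T_2$ add up to at most $4d$. Thus $\delta(C_1+C_2)$ has codimension at most $4d$ in $S$, and $\df(S)\leq4d$.
\end{proof}

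\section{Cutting along a hypersurface}\label{cut-sec}

We now attach a graded relation to a hypersurface and explain what its defects measure. Coefficients are complex unless otherwise indicated.

Let $X$ be a closed, connected, oriented manifold of dimension $2k+1$. Let $W\subset X$ be a closed cooriented hypersurface with components $W_e$, $e\in I$. Cutting along $W$ gives a compact manifold $X_W$ and two inclusions $i_1,i_2\colon W\to\partial X_W$. Set
\[
U=\bigoplus_eH^k(W_e),\qquad\Lambda=(i_1^*,i_2^*)\,H^k(X_W).
\]
By Poincar\'e--Lefschetz duality, $\Lambda$ has half the dimension of $H^k(\partial X_W)=U\oplus U$. So $(U,\Lambda)$ is a graded relation. Note that $\Lambda^*$ is the subspace $i_1H_k(W)+i_2H_k(W)$ of $H_k(X_W)$.

\begin{definition}
A \emph{free model} of $X$ is a chain complex $C$ of finitely generated free $\Z[\pi_1X]$--modules that is chain homotopy equivalent to the cellular chain complex of the universal cover. We write $c_j$ for the rank of $C_j$, and $z_k(C)$ for the dimension of the space of $k$--cycles in $\C\otimes_{\Z[\pi_1X]}C$.
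\end{definition}

\begin{proposition}\label{model}
Every free model $C$ of $X$ satisfies $c_k\geq z_k(C)\geq h(s)/4$ for all $s$.
\end{proposition}

\begin{proof}
We use the theorem of Cohn and Lewin that submodules of free $R$--modules are free~\cite{Co,Le}. Recording crossings with the $W_e$ gives a homomorphism $\pi_1X\to F$, and there is a Mayer--Vietoris sequence
\[
R\otimes H_k(W)\longrightarrow R\otimes H_k(X_W)\longrightarrow H_k(X;R)\longrightarrow R\otimes H_{k-1}(W).
\]
The first map sends $u\in H_k(W_e)$ to $x_e\otimes i_1u-1\otimes i_2u$. Its cokernel is the direct sum of $L$ and a free module. The image of the last map is free. Hence $L$ is a direct summand of $H_k(X;R)$.

In $R\otimes_{\Z[\pi_1X]}C$ the $(k-1)$--boundaries form a free module. So the module $Z_k$ of $k$--cycles is a free direct summand of $R\otimes C_k$, of some rank $d$. Then $\C\otimes_RZ_k$ is a $d$--dimensional space of cycles in $\C\otimes C_k$, which shows that $d\leq z_k(C)$. Since $Z_k$ surjects onto $L$, Theorem~\ref{gen} gives $h(s)\leq4d$.
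\end{proof}

For subsets of $X$ itself there is a more direct argument.

\begin{proposition}\label{sweep}
For each $s$, every Morse function $f\colon X\to\R$ has a regular value $t$ with $b_k(f^{-1}(t))\geq h(s)-b_k(X)$.
\end{proposition}

\begin{proof}
After a small isotopy of $W$, we may assume that $W$ misses the critical points of $f$ and that $f|_W$ is Morse with distinct critical values. For $t$ regular for both functions, let $X^t$, $W^t$ and $X_W^t$ be the sublevel sets. Let $A\subset H_k(W)$ and $B\subset H_k(X_W)$ be the images of $H_k(W^t)$ and $H_k(X_W^t)$.

The annihilator $S\subset U$ of $A$ is graded. As $t$ increases, its dimension falls from $D$ to $0$ in steps of at most one. Choose $t$ with $\dim S=s$.

The cokernel of $i_1-i_2\colon H_k(W^t)\to H_k(X^t_W)$ embeds in $H_k(X^t)$, and it surjects onto the cokernel of $i_1-i_2\colon A\to B$. Hence $\dim B\leq\dim A+b_k(X^t)$. Now $\Lambda\cap(S\oplus S)$ is the annihilator in $\Lambda$ of $i_1A+i_2A\subset B$, so it has dimension at least $D-\dim B$. It follows that $h(s)\leq\df(S)\leq b_k(X^t)$. Finally, $b_k(X^t)\leq b_k(f^{-1}(t))+b_k(X)$ by Mayer--Vietoris.
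\end{proof}

\section{Harmonic forms on the sphere at infinity}\label{sphere-sec}

In this section we study the analogue of $(U,\Lambda)$ in the universal cover. Let $n=2k+1$ with $k\geq2$, and let $M=\Gamma\backslash\Hy^n$ be a closed oriented hyperbolic manifold. Let $W\subset M$ be a closed, connected, embedded, cooriented, totally geodesic hypersurface.

\subsection{Walls and chambers}

The lifts of $W$ to $\Hy^n$ will be called \emph{walls}, and the components of their complement \emph{chambers}. Distinct walls are a positive distance apart, and the stabilizer of a wall acts cocompactly on it.

Fix a chamber $\Omega$. Each wall $P$ of $\Omega$ cuts off an open round ball $B_P\subset S^{2k}=\partial\Hy^n$ on the side away from $\Omega$. These balls have disjoint closures. Their union has full measure, because almost every geodesic ray in $M$ crosses $W$, by ergodicity of the geodesic flow. In particular $\Omega$ has a second wall $Q$, and hence infinitely many, namely the translates of $Q$ under $\Stab(P)$. The point of $P$ closest to another wall of $\Omega$ will be called a \emph{foot}. Since the set of feet is invariant under $\Stab(P)$, it accumulates at every point of $\partial P$.

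Let $\cH_P$ be the Hilbert space of complex $L^2$ harmonic $k$--forms on $P$. Nearest point projection $B_P\to P$ is conformal, and in dimension $2k$ the Hodge star and the $L^2$ norm on $k$--forms are conformally invariant. So $\cH_P$ is the space of closed and coclosed $L^2$ $k$--forms on $B_P$, and
\[
\cH_\Omega=\bigoplus_{P\subset\partial\Omega}\cH_P
\]
is a closed subspace of the $L^2$ $k$--forms on $S^{2k}$.

Let $\Theta$ be the self-adjoint unitary on the latter space that equals $1$ on exact forms and $-1$ on coexact forms. This is the Beurling--Ahlfors transform in dimension $2k$ (see~\cite{IM}). It commutes with M\"obius transformations and anticommutes with $*$. The orthogonal complement of $\cH_\Omega$ is the closed span of the forms $d\varphi$ and $*d\varphi$, with $\varphi$ compactly supported in one of the balls. Therefore $\Theta$ preserves $\cH_\Omega$. Its $+1$ eigenspace there is the closure of the set of orthogonal projections to $\cH_\Omega$ of smooth exact forms. We write $\Theta_{QP}\colon\cH_P\to\cH_Q$ for the blocks of $\Theta$.

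Given $x\in P$, identify $B_P$ conformally with the unit ball of $\R^{2k}$ so that $x$ corresponds to the origin. Expansion in spherical harmonics gives an orthogonal decomposition
\[
\cH_P=\bigoplus_{j\geq0}\cH_j(x),
\]
where $\cH_j(x)$ consists of the forms whose coefficients are homogeneous polynomials of degree $j$.

\begin{lemma}\label{blocks}
We have $\Theta_{PP}=0$. If $Q\neq P$ and $x\in P$ is the foot of $Q$, then $\Theta_{QP}$ is injective, and the eigenspaces of $\Theta_{PQ}\Theta_{QP}$ are the spaces $\cH_j(x)$.
\end{lemma}

\begin{proof}
In the coordinates above, $B_Q=\{|z|>\lambda\}$ for some $\lambda>1$. Let $\varrho$ be inversion in the unit sphere, and let $\omega\in\cH_j(x)$, extended by zero. The form $\omega+\varrho^*\omega$ is weakly closed, since its two pieces have the same pullback to the unit sphere. As $\varrho$ is conformal and reverses orientation, $*(\omega-\varrho^*\omega)=*\omega+\varrho^*(*\omega)$ is weakly closed as well. Since $H^k(S^{2k})=0$, it follows that $\Theta\omega=\varrho^*\omega$.

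This form vanishes on $B_P$, so $\Theta_{PP}=0$. Also
\[
\langle\Theta_{QP}\omega,\Theta_{QP}\omega'\rangle=\int_{|z|<1/\lambda}\langle\omega,\omega'\rangle ,
\]
so $\Theta_{PQ}\Theta_{QP}$ acts on $\cH_j(x)$ as the scalar $\lambda^{-2j-2k}$.
\end{proof}

\subsection{Irreducibility}

Let $\cH=\bigoplus_P\cH_P$, where the sum is now over all walls. Each wall has two sides, which the coorientation distinguishes, so
\[
\cH\oplus\cH=\bigoplus_\Omega\cH_\Omega .
\]
Thus $\Theta$ defines a $\Gamma$--equivariant operator on $\cH\oplus\cH$. For any operator $y$, we write $\wh y=y\oplus y$.

\begin{proposition}\label{irred}
Let $\sigma=\bigoplus_P\sigma_P$ be a bounded operator on $\cH$. If $\wh\sigma$ commutes with $\Theta$, then $\sigma$ is a scalar.
\end{proposition}

\begin{proof}
Fix a chamber $\Omega$ and a wall $P$ of it. By Lemma~\ref{blocks}, $\sigma_P$ preserves each $\cH_j(x)$, for every foot $x$. Evaluation at $x$ kills $\cH_j(x)$ for $j\geq1$ and maps $\cH_0(x)$ isomorphically onto $\bigwedge^kT_x^*P\otimes\C$. So there is an endomorphism $\sigma_x$ of the latter space with
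\[
(\sigma_P\omega)(x)=\sigma_x(\omega(x))\qquad\text{for all }\omega\in\cH_P.
\]

The elements of $\cH_0(x)$ are the constant forms on the ball. The value of such a form at $y$ is a positive multiple, depending only on $\dist(x,y)$, of the hyperbolic parallel transport of its value at $x$. Hence, for feet $x$ and $y$, parallel transport along the geodesic $xy$ intertwines $\sigma_x$ and $\sigma_y$.

It follows that $\sigma_x$ commutes with the holonomy of every nondegenerate geodesic triangle whose vertices are $x$ and two other feet. This holonomy is a rotation in the plane of the triangle, through an angle $\vartheta\in(0,\pi)$. Its eigenvalues on $k$--forms are $1$ and $e^{\pm i\vartheta}$, which are distinct. So $\sigma_x$ commutes with the infinitesimal rotation in that plane. The directions from $x$ to the other feet are dense, so $\sigma_x$ commutes with all of $\mathfrak{so}(2k)$. The two eigenspaces of $*$ are inequivalent irreducible representations of $\mathfrak{so}(2k)$. Therefore $\sigma_x=\alpha_P+\beta_P*$ for some scalars $\alpha_P,\beta_P$. These do not depend on $x$, because $*$ is parallel.

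For $\omega\in\cH_j(x)$, the form $(\sigma_P-\alpha_P-\beta_P*)\omega$ lies in $\cH_j(x)$ and vanishes at every foot. Being homogeneous, it vanishes on a dense set of rays from $x$, so it is zero. Thus $\sigma_P=\alpha_P+\beta_P*$.

Now let $Q$ be another wall of $\Omega$, and define $*$ on each ball by the orientation of $S^{2k}$. The injective operator $\Theta_{QP}$ anticommutes with $*$ and intertwines $\sigma_P$ with $\sigma_Q$. Hence $\alpha_P=\alpha_Q$ and $\beta_P=-\beta_Q$. Since $\Omega$ has at least three walls, all the $\beta_P$ vanish. Any two walls are connected through a sequence of adjacent chambers, so $\sigma$ is a scalar.
\end{proof}

\section{The defect in a tower of covers}\label{tower-sec}

We keep the notation of the previous section. Fix a wall $P_*$, and let $J$ be its stabilizer.

\begin{definition}
A sequence of finite index normal subgroups $\Gamma_i$ of $\Gamma$, with quotients $G_i$, is \emph{admissible} if the following conditions hold.
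\begin{enumerate}
\item[(A1)] Each $\gamma\notin J$ lies outside $J\Gamma_i$ for all large $i$.
\item[(A2)] The Cayley graphs of the $G_i$, for a fixed finite generating set of $\Gamma$, are expanders.
\item[(A3)] There are distinct walls $P_0,\dots,P_r$ of one chamber, with $r\geq1$, and a number $\nu$, such that for all $i$ the images of the groups $\Stab(P_j)$ in $G_i$ have at most $\nu$ elements in common.
\end{enumerate}
\end{definition}

The conjugates of $J$ have trivial intersection, so (A1) implies that each $\gamma\neq1$ lies outside $\Gamma_i$ for large $i$. Put $M_i=\Gamma_i\backslash\Hy^n$ and $m_i=|G_i|$. Let $W_i\subset M_i$ be the preimage of $W$, and let $(U_i,\Lambda_i)$ be its graded relation, with dimension $D_i$ and defect function $h_i$.

\begin{theorem}\label{expand}
For an admissible sequence there are $\theta,c>0$ such that $h_i(\lfloor\theta D_i\rfloor)\geq c\,m_i$ for all large $i$.
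\end{theorem}

We will show that subspaces of small defect give, in a limit, a projection commuting with $\Theta$, and that such a projection cannot be small.

\subsection{Cochains}

Triangulate $M$ smoothly with $W$ as a subcomplex. Orient the $k$--simplices of $W$, say $l$ in number, and lift them to $P_*$. The $\ell^2$ $k$--cochains on the union of the walls become $\ell^2(\Gamma)\otimes\C^l$. The bounded $\Gamma$--equivariant operators on this space form $M_l(\cL)$, where $\cL$ is the von Neumann algebra generated by the right translations. Those that preserve each wall form $M_l(\cL_J)$, where $\cL_J$ is generated by the right translations by $J$.

Let $p\in M_l(\cL_J)$ be the projection onto harmonic cochains. We use the $L^2$ de Rham theorem in the following form (\cite{Do}; see also~\cite[Section 1.4]{Lu2}). Integration over simplices, followed by $p$, is a bounded equivariant isomorphism from $\cH$ onto the range of $p$. Moreover, if a closed form on a wall has all its covariant derivatives in $L^2$, then it has the same image as its harmonic part.

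We identify $\cH$ with the range of $p$ by the unitary in the polar decomposition of this isomorphism. The isomorphism itself then becomes an invertible element $\iota$ of $pM_l(\cL_J)p$. The operators $\Theta$ and $\Pi=(\wh p+\Theta)/2$ become elements of $\wh pM_{2l}(\cL)\wh p$. Here $\C^{2l}$ indexes the simplices on the two sides of $W$.

By Lemma~\ref{blocks}, the product $\Theta_{P_0P_1}\cdots\Theta_{P_{r-1}P_r}$ is nonzero. Choose $k$--simplices $s_j$ in $P_j$, on the side facing the chamber in (A3), such that
\[
\kappa=\langle\Theta_{P_0P_1}\cdots\Theta_{P_{r-1}P_r}s_r,s_0\rangle\neq0.
\]

\subsection{The limiting algebra}

In the same way, $C^k(W_i)=\ell^2(G_i)\otimes\C^l$. The components of $W_i$ correspond to the left cosets $b$ of the image of $J$ in $G_i$. Let $z_b$ be the projection onto $\ell^2(b)$.

Fix a free ultrafilter, along which all limits will be taken. Let $\cM$ be the tracial ultraproduct of the algebras $\mathrm{End}\,\ell^2(G_i)$. On matrices over $\cM$ we use the trace
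\[
\Tr[y_i]=\lim\tr(y_i)/m_i .
\]
Right translations embed $\cL$ in $\cM$. We need three further subalgebras:
\begin{itemize}
\item $\cD$, the ultraproduct of the diagonal matrices;
\item $\cN=\cD\rtimes\Gamma$, the algebra generated by $\cD$ and $\cL$;
\item $\cG$, the ultraproduct of the operators that commute with all the $z_b$.
\end{itemize}
Write $E_\cD$, $E_\cN$ and $E$ for the trace-preserving conditional expectations onto them, applied entrywise to matrices. Thus $E[y_i]=[\sum_bz_by_iz_b]$.

By (A1), $E$ kills the translation by each $\gamma\notin J$. Hence $E$ restricts on $\cL$ to the expectation onto $\cL_J$, and $E_\cN(\cG)\subset\cD\rtimes J$. The two sides of a wall face different chambers, and $\Theta_{PP}=0$, so
\begin{equation}\label{half}
E(\Theta)=0,\qquad E(\Pi)=\wh p/2 .
\end{equation}
By (A2), the only $\Gamma$--invariant elements of $\cD$ are the scalars.

L\"uck's approximation theorem~\cite{Lu1,ES} says that, for a matrix over $\Z\Gamma$, the normalized dimensions of its kernels over the $G_i$ converge to the von Neumann dimension of its $\ell^2$--kernel. The limit of the kernel projections is dominated by the $\ell^2$--kernel projection, so the two are equal. In particular, identifying $U_i$ with the harmonic cochains on $W_i$, the projections onto $U_i$ represent $p$. Hence $D_i/m_i\to\chi$, where $\chi=\Tr p>0$. Let $\overline\Pi\in M_{2l}(\cM)$ be represented by the projections onto $\Lambda_i$.

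\begin{lemma}\label{limit}
$\overline\Pi$ is the range projection of $\wh\iota\,\Pi$.
\end{lemma}

\begin{proof}
Both projections have trace $\chi$, by~\eqref{half} and the equality $\dim\Lambda_i=D_i$. So it is enough to show that $\overline\Pi$ dominates the other.

Let $Z$ be the projection onto the $\ell^2$ $k$--cocycles on the disjoint union of the closed chambers, and let $\mathrm{res}$ be restriction to the boundary. By the approximation theorem, $Z$ is represented by the projections onto the cocycles of $M_i$ cut along $W_i$. Hence $\overline\Pi$ dominates the range projection of $\wh p\circ\mathrm{res}\circ Z$. It remains to show that the closure of the range of this operator contains the range of $\wh\iota\,\Pi$.

Work in the ball model, and let $\varphi$ be a smooth $(k-1)$--form on the closed ball. Integrating $d\varphi$ over the simplices of a chamber $\Omega$ gives a cocycle. These simplices fall into finitely many orbits under $\Stab(\Omega)$. On the $\gamma$--translate of a fixed simplex, the cocycle is $O(e^{-k\dist(0,\gamma0)})$.

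The group $\Stab(\Omega)$ acts freely and properly on $\bigcup_P B_P$, so the translates of a small ball in this set are disjoint. The $\gamma$--translate has measure at least a constant times $e^{-2k\dist(0,\gamma0)}$. Therefore the cocycle is square summable.

On a wall $P$, the form $d\varphi$ and all its hyperbolic covariant derivatives are $O(e^{-k\dist(0,\cdot)})$. They lie in $L^2$, since $P$ has volume growth exponent $2k-1$. The projection $B_P\to P$ extends to a diffeomorphism of closed balls that is the identity on the boundary. By Stokes' theorem, $d\varphi|_P$ and $d\varphi|_{B_P}$ therefore have the same harmonic part.

So $\wh p\circ\mathrm{res}$ takes our cocycle to $\wh\iota$ applied to the projection of $d\varphi|_{S^{2k}}$ to $\cH_\Omega$. As $\varphi$ and $\Omega$ vary, these projections span a dense subspace of the range of $\Pi$.
\end{proof}

\subsection{Subspaces of small defect}

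\begin{lemma}\label{commute}
Let $S_i\subset U_i$ be graded subspaces with $\lim\df(S_i)/m_i\leq0$, and let $t=\lim\dim S_i/D_i$. Then there is a projection $S\in pM_l(\cG)p$ such that $\wh S$ commutes with $\Theta$ and $E_\cN(S)=tp$.
\end{lemma}

\begin{proof}
The projections onto the $S_i$ represent a projection $S'\in pM_l(\cG)p$ with $\Tr S'=t\chi$ and $\Tr(\overline\Pi\wedge\wh{S'})\geq t\chi$. Let $S$ be the range projection of $\iota^{-1}S'$. It lies in $pM_l(\cG)p$ and has trace $t\chi$. By Lemma~\ref{limit}, $\Tr(\Pi\wedge\wh S)\geq t\chi$. On the other hand, \eqref{half} gives
\[
\Tr(\Pi\wh S\Pi)=\Tr(E(\Pi)\wh S)=t\chi .
\]
Since $\Pi\wh S\Pi\geq\Pi\wedge\wh S$, these two operators are equal. Thus $\Pi\wh S\Pi$ is a projection, which means that $\wh S$ commutes with $\Pi$, and so with $\Theta$.

Let $\sigma=E_\cN(S)$. Then $\sigma\in pM_l(\cD\rtimes J)p$, and $\wh\sigma$ commutes with $\Theta$. The Fourier coefficients of $\sigma$ lie in a separable $\Gamma$--invariant subalgebra $L^\infty(\mathcal X)$ of $\cD$. In the regular representation of the crossed product, $\sigma$ is a measurable equivariant family $(\sigma^x)_{x\in\mathcal X}$ of operators on $\cH$, each preserving every $\cH_P$, while $\Theta$ is a constant family. By Proposition~\ref{irred}, almost every $\sigma^x$ is a scalar. This scalar is a $\Gamma$--invariant function of $x$, hence is constant. Comparing traces gives $\sigma=tp$.
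\end{proof}

\begin{lemma}\label{large}
If $t>0$ in Lemma~\ref{commute}, then $t\geq|\kappa|^2/(2\chi\nu)$.
\end{lemma}

\begin{proof}
For $1\leq j\leq r$, let $u_j$ be the operator that takes $\gamma s_j$ to $\gamma s_{j-1}$ for all $\gamma\in\Gamma$ and kills all other simplices. It is a matrix unit times a right translation, so it is also defined over each $G_i$.

Represent $\Theta$ by self-adjoint contractions, and $S$ by projections that commute with the $z_b$. We suppress the index $i$ on these representatives. For a tuple of cosets $\bb=(b_1,\dots,b_{r-1})$, put
\[
\Theta_\bb=\Theta z_{b_1}\Theta\cdots z_{b_{r-1}}\Theta,\qquad u_\bb=u_1z_{b_1}u_2\cdots z_{b_{r-1}}u_r .
\]
We will compute, and then bound, the number
\[
\Xi=\lim\frac1{m_i}\sum_\bb\tr\bigl(\Theta_\bb^*\,\wh S\,u_\bb\,\wh S\bigr).
\]

Summing over $b_1,b_2,\dots$ in turn shows that $\sum_\bb\Theta_\bb^*\wh Su_\bb$ represents
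\[
\Theta E\bigl(\cdots\Theta E(\Theta\wh Su_1)u_2\cdots\bigr)u_r .
\]
Since $\wh S$ commutes with $\Theta$ and has entries in $\cG$, this equals $\wh Sy$, where $y$ is the same expression with $\wh S$ omitted. The element $y$ lies in $\wh pM_{2l}(\cL)$, so its trace can be computed in the universal cover. There the $b_j$ range over the walls. Only the orbit of $s_r$ contributes to the trace, and $u_\bb s_r$ vanishes unless $b_j=P_j$ for all $j$, in which case it is $s_0$. Hence $\Tr y=\overline\kappa$, and
\[
\Xi=\Tr(\wh Sy)=\Tr(E_\cN(\wh S)y)=t\,\overline\kappa .
\]

Next, $\sum_\bb\Theta_\bb^*\Theta_\bb\leq1$. Writing $\|\cdot\|_2$ for the unnormalized Hilbert--Schmidt norm, we get
\begin{equation}\label{first}
\lim\frac1{m_i}\sum_\bb\|\Theta_\bb\wh S\|_2^2\leq\Tr\wh S=2t\chi .
\end{equation}

For cosets $b_0$ and $b_r$, the operator $z_{b_0}u_\bb z_{b_r}$ is the sum of the rank one operators $gs_r\mapsto gs_0$, taken over those $g\in G_i$ for which $gs_j$ lies in the component $b_j$ for all $0\leq j\leq r$. These sets of elements $g$ partition $G_i$, and by (A3) each has at most $\nu$ elements. The blocks $\wh Sz_{b_0}u_\bb z_{b_r}\wh S$ for different pairs $(b_0,b_r)$ are orthogonal. By the Cauchy--Schwarz inequality,
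\[
\sum_\bb\|\wh Su_\bb\wh S\|_2^2\leq\nu\sum_{g\in G_i}\langle\wh Sgs_0,gs_0\rangle\,\langle\wh Sgs_r,gs_r\rangle .
\]
As functions of $g$, the two factors on the right represent translates of diagonal entries of $E_\cD(\wh S)=tE_\cD(\wh p)$. These entries are constants between $0$ and $t$. Therefore
\begin{equation}\label{second}
\lim\frac1{m_i}\sum_\bb\|\wh Su_\bb\wh S\|_2^2\leq\nu t^2 .
\end{equation}

Each term of $\Xi$ is the Hilbert--Schmidt inner product of $\wh Su_\bb\wh S$ with $\Theta_\bb\wh S$. So \eqref{first} and \eqref{second} give $t^2|\kappa|^2=|\Xi|^2\leq2\chi\nu t^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{expand}]
Choose $0<\theta<\min\{1,|\kappa|^2/(2\chi\nu)\}$. If no $c$ works, then along a subsequence there are graded subspaces $S_i$ with $\lfloor\theta D_i\rfloor/2\leq\dim S_i\leq\theta D_i$ and $\limsup\df(S_i)/m_i\leq0$. Take an ultrafilter on this subsequence. Then $\theta/2\leq t\leq\theta$, which contradicts Lemma~\ref{large}.
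\end{proof}

\begin{corollary}\label{tower}
For an admissible sequence there is $c>0$ such that the following hold for all large $i$.
\begin{enumerate}
\item Every free model of $M_i$ has $c_k\geq c\,m_i$ and $c_{k+1}\geq c\,m_i$.
\item Every free model of $M_i$ that vanishes in negative degrees has
\[
c_k-c_{k-1}+\dots+(-1)^kc_0\geq c\,m_i.
\]
\item Every Morse function on $M_i$ has a regular level set with $b_k\geq c\,m_i$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{expand} and Proposition~\ref{model}, $z_k(C)$ is at least a fixed positive multiple of $m_i$, and hence so is $c_k$. By Poincar\'e duality the dual complex $C^{n-*}$ is also a free model, and its rank in degree $k$ is $c_{k+1}$. This proves (1).

All $\ell^2$--Betti numbers of $M$ vanish~\cite[Theorem 1.62]{Lu2}, so $b_j(M_i)=o(m_i)$ for every $j$ by the approximation theorem. The alternating sum in (2) equals $z_k(C)-b_{k-1}(M_i)+b_{k-2}(M_i)-\cdots$, which gives (2). Part (3) follows in the same way from Proposition~\ref{sweep}.
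\end{proof}

\section{Congruence covers}\label{cong-sec}

Let $n=2k+1\geq5$. Let $\K\neq\mathbb Q$ be a totally real number field, with ring of integers $\cO$. Let $(\,,)$ be an $\cO$--valued symmetric bilinear form on $\cO^{n+1}$ that has signature $(n,1)$ at one real place and is definite at the others. The elements of its special orthogonal group over $\cO$ that lie in $SO_0(n,1)$ form a cocompact lattice $\Gamma_0$. Up to commensurability, these are the cocompact arithmetic lattices of \emph{simplest type}.

Let $\Gamma(q)$ be the kernel of reduction modulo the positive integer $q$. A \emph{congruence subgroup} is a subgroup $H\leq\Gamma_0$ containing some $\Gamma(q)$. We write $M_H=H\backslash\Hy^n$.

\begin{theorem}\label{cells}
There is $c>0$, depending only on $\Gamma_0$, such that for every torsion-free congruence subgroup $H$, every free model of $M_H$ satisfies
\[
c_k\geq c\vol(M_H)\qquad\text{and}\qquad c_{k+1}\geq c\vol(M_H).
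\]
If the model vanishes in negative degrees, then also
\[
c_k-c_{k-1}+\dots+(-1)^kc_0\geq c\vol(M_H).
\]
\end{theorem}

\begin{theorem}\label{levels}
There are $q_0\geq3$ and $c>0$ such that, for all sufficiently large multiples $q$ of $q_0$, every Morse function on $M_{\Gamma(q)}$ has a regular level set $\Sigma$ with
\[
b_k(\Sigma)\geq c\vol(M_{\Gamma(q)}).
\]
\end{theorem}

Lifting a fixed Morse function to finite covers shows that both bounds have the correct order of growth.

\begin{proof}[Proof of Theorems~\ref{cells} and~\ref{levels}]
Choose $v\in\cO^{n+1}$ with $(v,v)>0$, and let $P_*\subset\Hy^n$ be the hyperplane orthogonal to $v$. The form is anisotropic, so the stabilizer of $v$ acts cocompactly on $P_*$. Choose $q_0\geq3$ larger than twice the absolute value of every conjugate of $(v,v)$, and put $\Gamma=\Gamma(q_0)$. This group is torsion-free.

We first check, following Millson~\cite{Mi}, that $P_*$ projects to an embedded hypersurface. Suppose that $\gamma\in\Gamma$ and that $\gamma P_*$ meets $P_*$. Then $|(\gamma v,v)|\leq|(v,v)|$ at every real place. So $((\gamma v,v)-(v,v))/q_0$ is an algebraic integer all of whose conjugates have absolute value less than $1$, and it must vanish. Thus $\gamma v-v$ is isotropic, which forces $\gamma v=v$. Hence $P_*$ projects to a closed, embedded, cooriented hypersurface $W$, and $J=\Stab(v)$.

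We claim that the groups $\Gamma(q)$, as $q$ runs through the multiples of $q_0$, form an admissible sequence.

Every element of $J\Gamma(q)$ fixes $v$ modulo $q$, which gives (A1). Condition (A2) is property $(\tau)$ for congruence subgroups~\cite{BS,Cl}.

For (A3), take a chamber adjacent to $P_*$. Each of its walls has a normal vector in the orbit $\Gamma v$. The real span of these vectors is $J$--invariant and strictly contains $\R v$. Since $J$ acts irreducibly on $v^\perp$, the span is $\R^{n+1}$. Choose walls $P_0,\dots,P_n$ whose normals $v_0,\dots,v_n$ form a basis, and a positive integer $\Delta$ with $\Delta\cO^{n+1}\subset\sum_j\cO v_j$. A matrix $\gamma$ that fixes every $v_j$ modulo $q$ satisfies $\Delta(\gamma-1)\equiv0\pmod q$. There are at most $\Delta^{[\K:\mathbb Q](n+1)^2}$ such matrices modulo $q$. This proves (A3).

Theorem~\ref{levels} is now Corollary~\ref{tower}(3). For Theorem~\ref{cells}, choose a large multiple $q$ of $q_0$ with $\Gamma(q)\leq H$. A free model of $M_H$ restricts to a free model of $M_{\Gamma(q)}$. This multiplies every rank, and also the volume, by $[H:\Gamma(q)]$. Now apply parts (1) and (2) of Corollary~\ref{tower}.
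\end{proof}

\begin{corollary}\label{apps}
Let $H$ be a torsion-free congruence subgroup, and let $c$ be as in Theorem~\ref{cells}.
\begin{enumerate}
\item Every CW complex of finite type homotopy equivalent to $M_H$ has at least $c\vol(M_H)$ cells in each of the dimensions $k$ and $k+1$. Every Morse function on $M_H$ has at least that many critical points of each of the indices $k$ and $k+1$.
\item If $n=5$, then every presentation of $H$ with $g$ generators and $r$ relators satisfies $r-g\geq c\vol(M_H)-1$.
\item If the image of the zero section of $T^*M_H$ under a compactly supported Hamiltonian isotopy is transverse to the zero section, then they meet in at least $2c\vol(M_H)$ points.
\end{enumerate}
\end{corollary}

\begin{proof}
Cellular chain complexes and Morse complexes of universal covers are free models, which gives (1).

For (2), the presentation complex is the $2$--skeleton of a $K(H,1)$ of finite type, because $H$ has a finite classifying space. Apply the last inequality of Theorem~\ref{cells} with $k=2$.

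For (3), the theorem of Laudenbach and Sikorav~\cite{LS} identifies the intersection points with the critical points of a Morse function on some $M_H\times\R^N$ that is a nondegenerate quadratic form at infinity. After a shift in degree, its Morse complex over $\Z H$ is a free model.
\end{proof}

Arithmeticity was used only to produce an admissible sequence, and it can be avoided.

\begin{theorem}\label{nonarith}
Let $M$ be a closed hyperbolic manifold of dimension $n=2k+1\geq5$ that contains a closed immersed totally geodesic hypersurface. Then $M$ has a tower of finite covers, with injectivity radius tending to infinity, for which the conclusions of Corollary~\ref{tower} hold.
\end{theorem}

\begin{proof}
After passing to a finite cover, $M$ is oriented and the hypersurface is embedded and cooriented~\cite{Be}. By local rigidity~\cite{Rag} we may conjugate $\Gamma=\pi_1M$ into $GL_{n+1}(\cO[1/q_1])$, where $\cO$ is the ring of integers of a real number field and $q_1$ is a positive integer. The line fixed by $J$ is defined over this field, so $J=\Stab(v)$ for some $v\in\cO^{n+1}$. Choose $v_0,\dots,v_n$ and $\Delta$ as in the previous proof, working over $\cO[1/q_1]$.

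Let $\Gamma_i$ be the kernel of reduction modulo $p_1\cdots p_i$, where the $p_j$ are distinct, sufficiently large primes. Then (A1) holds as before, and (A3) holds with $\nu=1$.

Restriction of scalars makes $\Gamma$ a finitely generated group of rational matrices. Every Galois conjugate of $\Gamma$ is Zariski dense in a form of $SO_{n+1}$. So the radical of the Zariski closure of $\Gamma$ projects trivially to each factor, and the identity component of this closure is semisimple. Salehi Golsefidy and Varj\'u~\cite{SV} proved that when this identity component is perfect, the reductions modulo square-free integers with only large prime factors are expanders. This gives (A2).
\end{proof}

\section{Relations with previous work}\label{prev-sec}

\subsection{Lower bounds}

In dimension $3$, lower bounds for Heegaard genus come from sweepouts by surfaces of controlled area~\cite{BCW,La}. In higher dimensions, Gromov and Guth~\cite{GG} used isoperimetric inequalities to bound from below the simplicial volume of a fiber of a map. Simplicial volume controls the number of simplices in a triangulation, but not Betti numbers or the number of cells.

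Avramidi and Delzant~\cite{AD} bounded the number of critical points from below in terms of the injectivity radius. Their theorem applies to all closed hyperbolic manifolds, but for congruence covers its bound is far smaller than the volume. Avramidi, Okun and Schreve~\cite{AOS} found odd-dimensional aspherical manifolds with word hyperbolic fundamental group and linear growth of homology modulo $p$. Those manifolds are not locally symmetric.

Upper bounds for the number of cells in finite covers are the subject of~\cite{ABFG}, and the growth of deficiency is studied in~\cite{KN}. Corollary~\ref{apps}(2) gives lattices whose deficiency gradient is nonzero although all their $\ell^2$--Betti numbers vanish. In degree one, the growth of the number of cells is governed by cost~\cite{AN}, and a group without fixed price was recently constructed in~\cite{OA}. Our results concern degrees $k\geq2$, and do not use the theory of cost.

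\subsection{Sources of the method}

Besides the spherical families of~\cite{Ra,BR}, the proof of Lemma~\ref{BU} draws on a principle of Agrachev~\cite{Ag}: the topology of a system of quadratic inequalities is controlled by the inertia of the linear combinations of the forms. Theorem~\ref{expand} is a form of dimension expansion, and Lubotzky and Zelmanov~\cite{LZ} were the first to derive such expansion from a spectral gap. The identity $\Theta_{PP}=0$ is the higher-dimensional form of the classical fact that the Grunsky operator of a round disk vanishes.

\subsection{Questions}

Our constants come from a compactness argument and are not effective. The method also needs the walls to have $\ell^2$--cohomology, so it reaches only the two middle dimensions.

\begin{question}
Do congruence covers need linearly many cells in each of the dimensions $2\leq j<k$?
\end{question}

\begin{question}
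Do Theorems~\ref{cells} and~\ref{levels} hold for the odd-dimensional arithmetic hyperbolic manifolds that contain no totally geodesic hypersurface?
\end{question}

\end{document}
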